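\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qst}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\renewcommand{\P}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\renewcommand{\O}{\mathcal O}
\newcommand{\G}{\mathcal G}
\newcommand{\ara}{\operatorname{ara}}

\title[Projective varieties defined by $n-1$ equations]{Projective Varieties in Positive Characteristic Are Defined by $n-1$ Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be an algebraically closed field of characteristic $p>0$. By a theorem of Eisenbud--Evans and Storch, every nonempty closed subset of $\P^n_K$ is the zero set of $n$ forms. We prove that $n-1$ forms suffice for every irreducible variety of positive dimension, whatever its dimension, degree and singularities. Over the algebraic closure of a finite field we obtain a complete characterization: a closed set is the zero set of $n-1$ forms if and only if it is connected and has positive dimension. The bound is attained in every dimension. For example, an abelian variety of positive dimension needs exactly $n-1$ equations in each of its embeddings in $\P^n_K$.
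\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an algebraically closed field and let $X\subseteq\P^n_K$ be a closed set. The multiple structures supported on $X$ can be very complicated. Huneke, Mantero, McCullough and Seceleanu \cite{HMMS} showed that, even on a linear subspace, their projective dimension is not bounded by their codimension and multiplicity. One of the classical reasons for studying multiple structures, recalled in \cite{HMMS}, is the opposite problem: how simple can a scheme supported on $X$ be made? The basic measure is the \emph{arithmetic rank} $\ara X$, the least number of forms whose common zero set is $X$.

Kronecker's bound is $\ara X\le n+1$. Kneser lowered it by one for space curves, and the general case was settled in the early 1970s.

\begin{thm}[Eisenbud--Evans \cite{EE}, Storch \cite{St}]\label{Tee}
Every nonempty closed subset of $\P^n_K$ is the zero set of $n$ forms.
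\end{thm}

There are two known obstructions to saving one more equation. The zero set of $n-1$ forms has positive dimension, and it is connected \cite{H1}. Hartshorne \cite{H2} proved that these two conditions already force $H^{n-1}(\P^n\setminus X,\mathcal F)=0$ for all coherent $\mathcal F$, as a cover by $n-1$ affine open sets would. It is therefore natural to ask whether they suffice. For curves this is the set-theoretic complete intersection problem; see the survey \cite{L1}.

In characteristic $p$ the affine question is well understood. Cowsik and Nori \cite{CN} proved that affine curves are set-theoretic complete intersections. Lyubeznik \cite{L2} proved that every closed subset of $\A^n$ without isolated points is defined by $n-1$ equations. The projective results concern special families: monomial curves \cite{H3,Mo}, curves with a cuspidal plane projection \cite{F2}, and individual varieties such as the Segre product of a plane cubic and a line \cite{SW}. We know of no published improvement of Theorem~\ref{Tee} for general projective varieties of any given dimension. Our main theorem gives one in all dimensions.

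\begin{thm}\label{Tmain}
Let $K$ be an algebraically closed field of characteristic $p>0$, and let $X\subseteq\P^n_K$ be closed, with $n\ge2$.
\begin{enumerate}
\item If $X$ is irreducible of positive dimension, then $\ara X\le n-1$.
\item If $K=\Fp$, then $\ara X\le n-1$ if and only if $X$ is connected and has positive dimension.
\end{enumerate}
\end{thm}

This determines the arithmetic rank of large classes of varieties, in every embedding.

\begin{cor}\label{Cexact}
Let $X$ be connected of positive dimension, and assume that $X$ is irreducible or $K=\Fp$. If $X$ is a curve, or if $H^1_{\text{\'et}}(X,\Z/\ell)\ne0$ for some prime $\ell\ne p$, then $\ara X=n-1$.
\end{cor}

The proof is an induction on $n$. In characteristic $p$ there is a large group of homeomorphisms of $\P^n$ that preserve arithmetic rank, and for $n\ge4$ this group can move any curve into a hyperplane. We show that the obstruction to defining the affine part of $X$ by $n-2$ equations is carried by a curve, and we move that curve to infinity. A determinantal identity then joins the equations of the affine part to those of the part at infinity, at the cost of one more equation. The induction ends with curves in $\P^3$, for which we construct two equations directly. Characteristic $p$ is essential throughout. In characteristic zero even the smooth rational quartic is still under study \cite{Qu}.

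Section~\ref{Sb} fixes notation and states the known results that we use. Section~\ref{Sm} proves Theorem~\ref{Tmain} from the base cases listed in Proposition~\ref{Pbase}. Those cases are established in Section~\ref{Sc}. Section~\ref{Se} proves Corollary~\ref{Cexact} and gives examples and open questions.

\section{Background}\label{Sb}

From now on $K$ is algebraically closed of characteristic $p>0$. The letters $q,q',q_1,Q$ always denote powers of $p$. We write $V(-)$ for a zero set and $\widehat X$ for the affine cone over $X$.

A \emph{root form} is a function $s$ on $K^{n+1}$ such that $s^q$ is a form of degree $q$ for some $q$. Root forms make up a vector space that contains the linear forms. A \emph{shear} is a bijection of $K^{n+1}$ that replaces one coordinate $x_i$ by $x_i+s$, where $s$ is a root form in the other coordinates. Let $\G$ be the group generated by the shears and $\mathrm{GL}_{n+1}(K)$.

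The components of any $\psi\in\G$ are root forms. If $H$ is a form, then $(H\circ\psi)^q$ is a form for $q\gg0$. Hence $\psi$ induces a homeomorphism of $\P^n$, and
\[\ara\psi(X)=\ara X .\]

A finite universal homeomorphism in characteristic $p$ induces an isomorphism on perfections \cite[Lemma 3.8]{BS}. We use this in the following form.
\begin{itemize}
\item[(F)] If $A\subseteq B$ is a finite extension of reduced finitely generated $K$-algebras that is injective on closed points, then $B^q\subseteq A$ for some $q$.
\end{itemize}

\begin{lem}\label{Ldesc}
Let $Y$ be a closed subset of a projective space. Let $s_0,\dots,s_m,s$ be root forms such that $s_0,\dots,s_m$ have no common zero on $Y$. If $s$ is constant on the fibers of $(s_0,\dots,s_m):\widehat Y\to K^{m+1}$, then $s=f(s_0,\dots,s_m)$ on $\widehat Y$ for some root form $f$.
\end{lem}

\begin{proof}
Choose $q$ such that the $q$th powers of these functions are forms. The coordinate ring of $\widehat Y$ is finite over $A=K[s_0^q,\dots,s_m^q]$. Every closed point of $A[s^q]$ comes from $\widehat Y$, so (F) applies to $A\subseteq A[s^q]$. Take the homogeneous part of the resulting expression for a power of $s$.
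\end{proof}

We need two interpolation statements. The first follows from the Koszul complex, and the second from Riemann--Roch.

\begin{lem}\label{Lplane}
Let $A,B$ be coprime forms in three variables.
\begin{enumerate}
\item A form that lies in $(A,B)$ locally at every point of $\P^2$ lies in $(A,B)$.
\item In each degree at least $\deg A+\deg B-2$, there are forms with arbitrarily prescribed restriction to any subscheme of the scheme $A=B=0$.
\end{enumerate}
\end{lem}

\begin{lem}\label{Lrr}
Let $C$ be an integral projective curve and $Z\subset C$ a finite subscheme. A line bundle of degree greater than $2p_a(C)-2+\operatorname{length}Z$ has sections with arbitrarily prescribed restriction to $Z$.
\end{lem}

The next theorem collects the standard Bertini and connectedness theorems \cite{FL,J}.

\begin{thm}\label{Tbert}
Let $Y$ be an irreducible variety and $\varphi:Y\to\P^N$ a morphism whose image has dimension at least $2$. The preimage of a general hyperplane is irreducible. If $Y$ is projective, the preimage of every hyperplane is connected.
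\end{thm}

Finally, we recall a result of Boraty\'nski \cite{Bo}, with its proof.

\begin{prop}\label{Pbor}
Let $Y\subseteq\A^n$ be open and closed in $V(f_1,\dots,f_c)$. Then $Y$ is the zero set of $c$ polynomials.
\end{prop}

\begin{proof}
Choose a polynomial $e$ equal to $0$ on $Y$ and to $1$ on the rest of $V(f_1,\dots,f_c)$. On the open set $e(1-e)\ne0$, the row $\mathbf f=(f_1,\dots,f_{c-1},f_c^{(c-1)!})$ is unimodular. By Suslin's $n!$ theorem it is a row of an invertible matrix there. Use this matrix to glue the trivial bundle on $\{e\ne1\}$, with section $\mathbf f$, to the trivial bundle on $\{e\neq0\}$, with section $(1,0,\dots,0)$. The result is a bundle of rank $c$ on $\A^n$ with a section vanishing exactly on $Y$. It is trivial by the Quillen--Suslin theorem. Both theorems are proved in \cite{Lam}.
\end{proof}

\section{Main Results}\label{Sm}

\subsection{The method of proof}

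General equations for $X$ leave a residual variety. With $n-2$ equations the residue is a surface, and it meets $X$ in at most a curve. On an affine space that avoids this curve, Proposition~\ref{Pbor} removes the residue. The following definition records what is needed.

\begin{defn}
Let $D\subseteq X\subset\P^n$ be closed sets. We say that $X$ is \emph{isolated off $D$} if the following holds for every form $t$ of positive degree that vanishes on $D$: there are $n-2$ forms vanishing on $X$ such that $X\setminus V(t)$ is open in their common zero set.
\end{defn}

This property persists if $D$ is enlarged. We show that $D$ can always be taken to have dimension at most one. For an irreducible surface it can be taken finite, which will keep the hyperplane sections in the induction irreducible.

\subsection{The inductive step}

The first lemma holds in any characteristic. Its use of a determinant follows an idea of Barile and Terai \cite{BT}.

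\begin{lem}\label{Lglue}
Let $X\subseteq\P^n$ be closed and let $H$ be a hyperplane. Suppose that $X\setminus H\subseteq\A^n$ is the zero set of $c$ polynomials, and that $X\cap H\subseteq H$ is the zero set of $c$ forms of positive degree. Then $\ara X\le c+1$.
\end{lem}

\begin{proof}
Let $H=V(t)$ with $t$ linear. Homogenize the affine equations and multiply them by powers of $t$. This gives forms $g_1,\dots,g_c$ of one degree that vanish on $X$ and define it off $H$. By the Nullstellensatz, a power of each equation of $X\cap H$ is congruent modulo $t$ to a form vanishing on $X$. So there are also forms $h_1,\dots,h_c$ of one positive degree that vanish on $X$ and define $X\cap H$ in $H$.

Each $th_i$ vanishes on $V(g_1,\dots,g_c)$. For $N\gg0$ we can therefore write
\[(th_i)^N=\sum_j b_{ij}g_j,\qquad b_{ij}\in(g_1,\dots,g_c).\]
Put $M=N\deg h_1-\deg g_1>0$. The entries of $B=(b_{ij})$ may be taken to be forms of degree $M+N$. Set
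\[f_0=\det(B+t^{M+N}\mathrm{Id})-t^{c(M+N)},\qquad f_i=h_i^N+t^Mg_i\quad(1\le i\le c).\]
These forms vanish on $X$, because $B$ does.

Consider a common zero of $f_0,\dots,f_c$. If $t=0$ there, then all $h_i$ vanish, so the point lies in $X$. If $t\ne0$, then $f_0=0$ shows that $B+t^{M+N}\mathrm{Id}$ is invertible. Since
\[t^N(f_1,\dots,f_c)^{\mathsf T}=(B+t^{M+N}\mathrm{Id})(g_1,\dots,g_c)^{\mathsf T},\]
all $g_i$ vanish, and again the point lies in $X$.
\end{proof}

Call a form \emph{flat} if, in some linear coordinates, it equals $x_n^q-f(x_0,\dots,x_{n-1})$ with $f$ a form of degree $q$. The shear $x_n\mapsto x_n-f^{1/q}$ carries the zero set of such a form onto a hyperplane.

\begin{lem}\label{Lflat}
Let $n\ge4$, and let $D\subseteq X\subsetneq\P^n$ be closed with $\dim D\le1$. Then some flat form $t$ vanishes on $D$. If $X$ is irreducible, $\dim X\ge2$ and $\dim D\le\dim X-2$, then $t$ can be chosen so that $X\cap V(t)$ is irreducible.
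\end{lem}

\begin{proof}
The lines joining two distinct points of $D$ sweep out a set of dimension at most $3$. Choose coordinates so that $(0:\cdots:0:1)$ lies neither on this set nor on $X$. The projection $\pi$ from this point is finite on $X$ and injective on $D$. Lemma~\ref{Ldesc} gives a flat form $t_0=x_n^q-f$ that vanishes on $D$.

For the second claim, take $q'\gg0$. Consider the linear system spanned by $t_0^{q'}$ and the forms of degree $qq'$ in $x_0,\dots,x_{n-1}$ that vanish on $\pi(D)$. The latter forms embed $\P^{n-1}\setminus\pi(D)$. Thus on $X$ the system has a base locus of dimension at most $\dim D$, and it defines a generically finite map. A general member $t$ is flat up to a scalar. By Theorem~\ref{Tbert}, $X\cap V(t)$ is irreducible off the base locus. Every component of $X\cap V(t)$ has dimension at least $\dim X-1>\dim D$, so none lies in the base locus.
\end{proof}

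\begin{prop}\label{Piso}
Let $n\ge4$ and let $X\subsetneq\P^n$ be closed.
\begin{enumerate}
\item $X$ is isolated off a closed subset of dimension at most $1$.
\item If $X$ is an irreducible surface, then $X$ is isolated off a finite subset.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Take $n-2$ general forms of large degree that vanish on $X$. The part of their zero set outside $X$ has dimension at most $2$. Its closure meets $X$ in a set $D$ of dimension at most $1$, and $X\setminus D$ is open in the zero set.

(2) We first build a multiple structure on $X$ that is a local complete intersection outside a finite set, by the method of \cite{CN}. We then double it, by the method of \cite{F1}.

Let $\pi:X\to\P^3$ be the projection from a general linear space of dimension $n-4$. Meeting this center is a condition of codimension $3$ on a line and of codimension $2$ on a plane. This has three consequences:
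\begin{itemize}
\item the pairs of distinct points with the same image form a set of dimension at most $1$;
\item only finitely many such pairs involve a singular point of $X$;
\item $\pi$ ramifies at only finitely many smooth points of $X$.
\end{itemize}
Thus $\pi$ is finite and birational onto a surface $V(F)$, with $F$ irreducible. Let $\Delta$ be the closure of the set of points that occur in such pairs. With finitely many exceptions, each point of $X$ either lies off $\Delta$ or is a smooth point where $\pi$ is unramified.

Let $\mathcal P$ be the ideal sheaf of $X$ and $\mathcal P^{[q]}$ its Frobenius power. Let $\mathcal I$ be the $\mathcal P$-primary ideal sheaf that agrees with $(F)+\mathcal P^{[q]}$ at the generic point of $X$. We claim that for $q\gg0$ it is a complete intersection at points of both kinds. Work in a standard affine chart of $\P^3$, and let $y_4,\dots,y_n$ be coordinates on the fibers of the projection.

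Over $V(F)\setminus\pi(\Delta)$ the map $\pi$ is finite and bijective. By (F), for one $q$ we have locally $y_i^q=h_i$ on $X$, with $h_i$ regular functions on open subsets of $\P^3$. The complete intersection $(F,y_4^q-h_4,\dots,y_n^q-h_n)$ is supported on $X$. At a general point we have $\mathcal P=(F,y_i-\zeta_i)$ with $\zeta_i^q\equiv h_i$ modulo $F$, so this complete intersection agrees there with $\mathcal I$. Both ideals are unmixed, so they are equal.

At a smooth unramified point, pass to the completion. There $\mathcal P=(F_1,y_i-\zeta_i)$ is prime, where $F_1$ and the $\zeta_i$ are power series on $\P^3$, and $F=F_1F_2$ with $F_2\notin\mathcal P$. The $\mathcal P$-primary ideal $(F_1,(y_i-\zeta_i)^q)$ agrees with $\mathcal I$ after localizing at $\mathcal P$, hence equals $\mathcal I$. This proves the claim.

Let $Y$ be the scheme defined by $\mathcal I$, and put $c=n-2$. Outside a finite set $D$, the sheaf $\mathcal N=\mathcal I/\mathcal I^2$ is a vector bundle of rank $c\ge2$ on $Y$. Put $\mathcal M=(\det\mathcal N)^{-1}(j)$. For $j\gg0$ the bundle $\mathcal Hom(\mathcal N,\mathcal M)$ is globally generated on $Y\setminus D$. A general section is surjective outside a finite set, which we add to $D$.

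On $\P^n\setminus D$, let $\mathcal J$ be the kernel of $\mathcal I\to\mathcal M$. Locally $\mathcal I=(\phi_1,\dots,\phi_c)$ and $\mathcal J=(\phi_1,\dots,\phi_{c-1},\phi_c^2)$. There is an exact sequence
\[0\to\mathcal M^{2}\to\mathcal J/\mathcal I\mathcal J\to\mathcal N\to\mathcal M\to0 .\]
Hence $\mathcal E=\mathcal J\otimes\O_X$ is a bundle of rank $c$ on $X\setminus D$ with determinant $\O(j)$.

Take general forms $f_1,\dots,f_{c-1}$ of a large degree $a$ in $\mathcal J$. They are independent in $\mathcal E$ outside a finite set, which we also add to $D$. The quotient of $\mathcal E$ by them is isomorphic to $\O(b)$, where $b=j+(c-1)a$.

Now let $t$ vanish on $D$. Since $\P^n\setminus V(t)$ is affine, the section $1$ of $\O(b)\otimes\O(-b)$ lifts to a section $f_c/t^i$ of $\mathcal J(-b)$ there, where $f_c$ is a form vanishing on $X$. By Nakayama's lemma, $f_1,\dots,f_c$ generate $\mathcal J$ at every point of $X\setminus V(t)$. So $X\setminus V(t)$ is open in their zero set.
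\end{proof}

\begin{prop}\label{Pstep}
Suppose that $X\subset\P^n$ is isolated off $D$, and that the flat form $t$ vanishes on $D$. Let $\psi\in\G$ carry $V(t)$ onto a hyperplane $H$. If $\psi(X)\cap H$ is the zero set of $n-2$ forms of positive degree in $H$, then $\ara X\le n-1$.
\end{prop}

\begin{proof}
Transport by $\psi$ the $n-2$ forms given by the definition. We find that $\psi(X)\setminus H$ is open and closed in the zero set of $n-2$ polynomials on $\A^n$. By Proposition~\ref{Pbor} it is itself the zero set of $n-2$ polynomials. Now apply Lemma~\ref{Lglue}.
\end{proof}

\subsection{The base cases}

The following is proved in Section~\ref{Sc}.

\begin{prop}\label{Pbase}
Let $C\subset\P^3$ be a curve. Then $\ara C=2$ in each of these cases:
\begin{enumerate}
\item $C$ is irreducible;
\item $C$ is connected and $K=\Fp$.
\end{enumerate}
\end{prop}

\subsection{Proof of the Main Theorem}

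\begin{proof}[Proof of Theorem~\ref{Tmain}]
The necessity in (2) is the connectedness theorem of \cite{H1}. We prove the upper bounds by induction on $n$. We may assume $X\ne\P^n$, and the case $n=2$ is clear.

(1) For $n=3$, the set $X$ is a surface or is covered by Proposition~\ref{Pbase}. Let $n\ge4$.

If $X$ is a curve, it is trivially isolated off $D=X$, and Lemma~\ref{Lflat} gives a flat form $t$ with $X\cap V(t)=X$. If $\dim X\ge2$, Proposition~\ref{Piso} shows that $X$ is isolated off a set $D$ with $\dim D\le\min\{1,\dim X-2\}$. Lemma~\ref{Lflat} then gives a flat form $t$ vanishing on $D$ with $X\cap V(t)$ irreducible.

In both cases $X\cap V(t)$ is irreducible of positive dimension. By induction its image in $H\cong\P^{n-1}$ is defined by $n-2$ forms. Proposition~\ref{Pstep} finishes the proof.

(2) Let $n=3$. If $X$ is a curve, use Proposition~\ref{Pbase}. Otherwise $X=V(t)\cup C$, where $t$ is a form of positive degree and $C$ is a curve or is empty. Each component of $C$ meets $V(t)$, which is connected. So there is a curve $C_1\subset V(t)$ such that $C\cup C_1$ is connected. Write $C\cup C_1=V(F,G)$. Then $X=V(tF,tG)$.

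Let $n\ge4$. By Proposition~\ref{Piso}, $X$ is isolated off a set of dimension at most $1$. Since $X$ is connected, we can enlarge this set to a connected curve $D\subseteq X$ that meets every component of $X$ and contains the one-dimensional components. Let $t$ be a flat form vanishing on $D$. For each component $X_i$ of dimension at least $2$, the set $X_i\cap V(t)$ is connected by Theorem~\ref{Tbert}, and it meets $D$. Thus $X\cap V(t)$ is connected and has positive dimension. Induction and Proposition~\ref{Pstep} finish the proof.
\end{proof}

\section{Curves in $\P^3$ and Their Equations}\label{Sc}

Let $T=K[x_0,x_1,x_2]$. Projection always means projection to $\P^2$ from $(0:0:0:1)$. We first find two equations for a curve whose projection has few double points compared with its degree. We then use $\G$ to put any irreducible curve in this position. Finally we treat unions.

\subsection{Separating double points}

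The following identity is a variant of the classical construction of contact surfaces from symmetric matrices; see \cite{Va,KU}.

\begin{lem}\label{Lid}
Let $F_1=Pu(u+av)+Sv^2$ be a homogeneous identity in $T$, and let $x$ be a variable of degree $\deg(aP)>0$. Put
\[\Phi=x^2+aPx+PS,\qquad \Psi=Pu^2-2uvx-v^2(ax+S).\]
Fix a point of $K^3$ at which $P=0$ or $(u,v)\ne(0,0)$. Then $\Phi=\Psi=0$ has exactly one solution $x$ if $F_1=0$ at the point, and none otherwise. Where $Pv\ne0$, any solution equals $Pu/v$.
\end{lem}

\begin{proof}
If $P=0$, then $\Phi=0$ forces $x=0$, and then $\Psi=-F_1$. Let $P\ne0$. Since
\[P\Psi=(Pu-vx)^2-v^2\Phi,\]
the system is equivalent to $\Phi=0$ and $vx=Pu$. If $v\ne0$, substituting $x=Pu/v$ gives $\Phi=PF_1/v^2$. If $v=0$ and $u\ne0$, there is no solution, and $F_1=Pu^2\ne0$.
\end{proof}

\begin{defn}\label{Dnodal}
Let $C\subset\P^3$ be an irreducible curve that misses the center of projection, with image $\overline C$. We call $C$ \emph{$\epsilon$-nodal} if there are a form $F$ with $V(F)=\overline C$, not necessarily reduced, and a finite set $W\subset\overline C\setminus V(x_0)$ with these properties.
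\begin{enumerate}
\item Each point of $\overline C\setminus W$ has one preimage in $C$. Each $w\in W$ has two preimages $w'$ and $w''$.
\item In the completed local ring of $\P^2$ at $w\in W$, with $x_0=1$, we have $F=\xi\eta$. Here $\xi$ vanishes on the branches of $C$ through $w'$, and $\eta$ vanishes on those through $w''$.
\item There are coprime forms $A,B$, of positive degree at most $\epsilon\deg F$, that lie in $(\xi,\eta)$ for every $w\in W$.
\end{enumerate}
\end{defn}

\begin{prop}\label{Pnodal}
Let $r\ge4$ be a power of $p$, and let $\epsilon=1/(16r^7)$. Every $\epsilon$-nodal curve $C$ has $\ara C=2$.
\end{prop}

\begin{proof}
Put $q=r^4$. We will write $F^q$ in the shape required by Lemma~\ref{Lid}, and then match the resulting curve with $C$ by a shear.

\emph{Step 1: degrees.} For a large power $\kappa$ of $p$, the interval from $\kappa/(1-2r^{-3})$ to $\kappa/(1-3r^{-3})$ contains a multiple $m=j\deg F$ of $2r^3\deg F$. Replace $F,\xi,\eta$ by their $j$th powers, so that $\deg F=m$. Set
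\[e=\frac m{2r^3},\qquad k=m-2e-\kappa,\qquad\text{so that}\quad 2e\le k\le4e .\]
At $w\in W$ put $J=(\xi,\eta)$. The forms $A^{8qj}$ and $B^{8qj}$ lie in $J^{4q}$ and have degree at most $e$. So the forms of degree $e$ that lie in $J^{4q}$ at every $w\in W$ have only finitely many common zeros. Call these forms \emph{admissible}. A general admissible form is coprime to any given nonzero form.

\emph{Step 2: two interpolations.} For $w\in W$ put $\alpha=(x_3(w')-x_3(w''))^{-\kappa}$, where $x_0=1$. Apply Lemma~\ref{Lplane}(2) to two coprime admissible forms. It gives a form $U$ of degree $k$ with
\[U\equiv\alpha\,(\xi-\eta^{r^3-1})\pmod{J^{4q}}\qquad\text{at each } w\in W .\]
Adding a multiple of an admissible form if necessary, we may assume that $U$ is coprime to $F$.

Next we choose a form $h$ of degree $r(m-k)$ such that
\begin{align*}
h&\equiv\alpha^{-r}\eta^r+U^{q-r}\pmod{J^{4q}}&&\text{at each }w\in W,\\
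h&\in(F^{r-1},U^{r(r-1)})&&\text{at each other point of }V(F,U).
\end{align*}
To see that $h$ exists, take admissible forms $A_1,B_1$ such that $A_1F^{r-1}$ and $B_1U^{r(r-1)}$ are coprime. The conditions on $h$ are imposed on a subscheme of their intersection. The sum of their degrees is at most $r(m-k)$, because $2e+r^2k\le m$. So Lemma~\ref{Lplane}(2) applies.

Define
\[u=U^q,\qquad v=F^r-U^rh,\qquad a=x_0^{\,qk-rm},\qquad \mathfrak b=\bigl(u(u+av),\,v^2\bigr).\]
The exponent of $x_0$ is nonnegative since $rm=2qe$. The set $V(\mathfrak b)=V(u,v)=V(U,F)$ is finite, and one checks directly that $(u,v)^3=(u,v)\mathfrak b$.

\emph{Step 3: local membership.} Let $w\in W$ and put $I=(\xi^q,\eta^q)$, so that $J^{4q}\subseteq I^2$. Modulo $J^{4q}$ we have
\[F\equiv\alpha^{-1}U\eta+\eta^{r^3},\qquad F^r\equiv\alpha^{-r}U^r\eta^r+\eta^q,\qquad v\equiv\eta^q-u .\]
Therefore
\begin{equation}\label{Euv}
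u\equiv\alpha^q\xi^q,\qquad u+v\equiv\eta^q\pmod{I^2}.
\end{equation}
It follows that $(u,v)=I$ and that $F^q\equiv\alpha^{-q}u(u+av)$ modulo $(u,v)^3$.

At any other point of $V(U,F)$, put $\mathfrak a=(F,U^r)$. Modulo $v$ we have $F^r=U^rh\in U^r\mathfrak a^{r-1}$, and hence $\mathfrak a^r=U^r\mathfrak a^{r-1}$. Iterating gives $F^{r-1+r^3}\in(u,v)$. Since $3(r-1+r^3)\le r^4$, we get $F^q\in(u,v)^3$ at this point.

Thus $F^q$ lies in $\mathfrak b$ locally everywhere. By Lemma~\ref{Lplane}(1),
\[F^q=Pu(u+av)+Sv^2\]
for some forms $P$ and $S$. The two generators of $\mathfrak b$ are a regular sequence, so the value of $P$ at a point of $V(u,v)$ can be read from any local expression. Hence $P(w)=\alpha^{-q}$ for $w\in W$, and $P$ vanishes at the other points of $V(u,v)$.

\emph{Step 4: matching.} We have $\deg(aP)=qm-qk-rm=q\kappa$, which is a power of $p$. Let $C^*=V(\Phi,\Psi)\subset\P^3$ be given by Lemma~\ref{Lid}, with $x=x_3^{q\kappa}$. It is finite over $\overline C$, with exactly one point over each point of $\overline C\setminus W$. Every component of $C^*$ has positive dimension, so $C^*$ is an irreducible curve.

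Let $E\subset\P^4$ be the unique one-dimensional component of the fiber product of $C$ and $C^*$ over $\overline C$. Write $x_3$ and $x_3^*$ for its last two coordinates. We compute $x_3^*$ at the points of $E$ over $w\in W$, by taking the limit of $Pu/v$ along branches and using \eqref{Euv}.
\begin{itemize}
\item On a branch through $w'$ we have $\xi=0$. The limit is $0$, so $x_3^*=0$.
\item On a branch through $w''$ we have $\eta=0$. The limit is $-\alpha^{-q}$, so $x_3^*=x_3(w'')-x_3(w')$.
\end{itemize}
In both cases $x_3^*-x_3=-x_3(w')$. Thus $x_3^*-x_3$ is constant on the fibers of $\widehat E\to K^3$. By Lemma~\ref{Ldesc} it is a root form in $x_0,x_1,x_2$ on $\widehat E$. The corresponding shear carries $C$ onto $C^*$, so $\ara C=\ara C^*=2$.
\end{proof}

\subsection{Changing one coordinate}

Fix an irreducible curve $C\subset\P^3$. A \emph{frame} is the quadruple of functions on $\widehat C$ obtained by restricting an element of $\G$. A frame is injective on $\widehat C$, and a permutation of a frame is a frame. We change frames one entry at a time, as in the theory of affine embeddings \cite{Ka}.

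\begin{lem}\label{Lchange}
Let $(s_0,s_1,s_2,s_3)$ be a frame such that $(s_0:s_1)$ is nonconstant on $C$. After a general multiple of $s_2$ is added to $s_3$, there is a finite set $\Sigma\subset C$ with the following property. If a root form $y$ agrees over $\Sigma$ with $s_2+\gamma s_3$ for some $\gamma\in K$, then $(s_0,s_1,y,s_3)$ is a frame.
\end{lem}

\begin{proof}
The pairs of distinct points with $s_1\ne0$ and equal values of $s_0/s_1$ form a set of dimension at most one. On each such pair, one of $s_2/s_1$ and $s_3/s_1$ takes different values. After the stated change, $s_3/s_1$ separates all but finitely many of these pairs, and $s_0,s_1,s_3$ have no common zero on $C$. Let $\Sigma$ consist of the zeros of $s_1$ and the points in the remaining pairs. Then $y-s_2$ is constant on the fibers of $(s_0,s_1,s_3):\widehat C\to K^3$. Apply Lemma~\ref{Ldesc}.
\end{proof}

The set $\Sigma$ may be enlarged, and it retains its property over any algebraically closed extension of $K$. By Serre vanishing, the $q$th root of a section of $\O_C(q)$ is the restriction of a root form.

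\subsection{Construction of a nodal model}

\begin{prop}\label{Pmodel}
Let $C\subset\P^3$ be an irreducible curve and let $\epsilon>0$. After a suitable algebraically closed extension of $K$, there is $\psi\in\G$ such that $\psi(C)$ is $\epsilon$-nodal.
\end{prop}

\begin{proof}
Fix a power $\rho$ of $p$ with $\rho\ge10/\epsilon$, and put $\delta=1/(4\rho^2)$. Let $d=\deg C$.

\emph{Step 1: a pencil of relatively small degree.} Choose a smooth point $z_0\in C$. Choose coordinates with $V(x_0,x_1)\cap C=\{z_0\}$ and $x_2(z_0)\ne0$, and with $x_1$ not identically zero on $C$.

Apply Lemma~\ref{Lchange} to change $x_0$ while keeping $x_1$ and $x_2$, and include the zeros of $x_1$ in $\Sigma$. For $q\gg0$, Lemma~\ref{Lrr} gives a nonzero section $\sigma$ of $\O_C(q)$ that equals $x_0^q$ on $\Sigma$ and vanishes at $z_0$ to order at least $(1-\delta)qd$. Replace $x_0$ by $\sigma^{1/q}$. The only common zero of $\sigma$ and $x_1$ is $z_0$.

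Now change $x_1$ in the same way, keeping $\sigma^{1/q}$ and $x_2$, and including the zeros of $\sigma$ in the new $\Sigma$. For $q_1\gg q$ we replace $x_1$ by $\sigma_1^{1/q_1}$, where $\sigma_1$ is a section of $\O_C(q_1)$ that vanishes at $z_0$ to order at least $(1-\delta)q_1d$. We also require $\sigma_1$ to have a simple zero at some smooth point outside $\Sigma$.

Put $L=\O_C(q_1)$ and $\sigma_0=\sigma^{q_1/q}$. We have obtained a frame $(s_0,s_1,s_2,s_3)$ with $s_i^{q_1}=\sigma_i$ for $i=0,1$. The only common zero of $\sigma_0$ and $\sigma_1$ is $z_0$. The function $t=\sigma_1/\sigma_0$ is separable, and its degree $e$ is at most $\delta\deg L$.

\emph{Step 2: the third coordinate.} Apply Lemma~\ref{Lchange} once more, now to change $s_2$. Enlarge $\Sigma$ so that it contains the zeros of $\sigma_0$ and the singular points, is a union of fibers of $t$, and contains the ramification points of $t$. Then $t$ maps $C^\circ=C\setminus\Sigma$ onto an open subset of $\A^1$ by a finite \'etale map of degree $e$. For general $\gamma$, the function $s=s_2+\gamma s_3$ is nonzero at $z_0$, and $(s_0:s_1:s)$ is injective on $\Sigma$.

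Let $Q\gg0$, and put $\nu=Q\deg L$. Let $\mathcal A$ be the affine space of sections $y$ of $L^Q$ that equal $s^{q_1Q}$ on $\Sigma$. Each $y\in\mathcal A$ gives a frame $(s_0,s_1,y^{1/(q_1Q)},s_3)$. Write $Y=y/\sigma_0^Q$, and put
\[\Gamma=\{(z,z')\in C^\circ\times C^\circ: z\ne z',\ t(z)=t(z')\},\qquad \Delta Y=Y(z)-Y(z').\]
In the new frame, the pairs identified by the projection are exactly the zeros of $\Delta Y$ on $\Gamma$.

Call $y$ \emph{good} if these zeros are simple and no three points of $C^\circ$ have the same values of $t$ and $Y$. By Lemma~\ref{Lrr}, each way of failing imposes two independent conditions at a position that varies in a one-dimensional family. So the sections that are not good lie in a proper closed subset $\mathcal B\subset\mathcal A$. For good $y$, the plane curve traced by $(t,Y)$ has an ordinary node at each identified pair.

We must choose $y$ so that no curve of small degree contains too many nodes. Put $N=\rho Q$. Choose distinct values $t_1,\dots,t_\rho\in t(C^\circ)$ and distinct constants $c_1,\dots,c_\rho$. Let $y_0$ be a section of $L^Q$ that vanishes on $\Sigma$ and satisfies
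\[Y_0=c_i+\beta_z(t-t_i)^N+\text{higher terms}\]
at each point $z$ over $t_i$, where the constants $\beta_z$ are distinct. This is possible by Lemma~\ref{Lrr}, since $\rho eN\le\nu/4$ and $Q$ is large.

Every component of $\Gamma$ passes over $t_1$, so $\Delta Y_0$ has finitely many zeros. Choose $y_1\in\mathcal A\setminus\mathcal B$ such that $\Delta Y_1$ vanishes at none of them. Let $\lambda$ be an indeterminate, let $k=K(\lambda)$, and extend the ground field to $\overline k$. The section $y_1+\lambda^{-1}y_0$ lies in $\mathcal A\setminus\mathcal B$. We rescale it by $\lambda$, so that from now on
\[Y=Y_0+\lambda Y_1 .\]
The identified pairs are the geometric points of the generic fiber $\Omega$ of the morphism
\[\mu=-\Delta Y_0/\Delta Y_1:\Gamma\to\P^1_K .\]
This fiber is a finite $k$-scheme with one point on each component of $\Gamma$.

The poles of $Y_0$ and $Y_1$ are bounded by one divisor of degree $\nu$. Consider a union of components of $\Gamma$ that has degree $e'$ over $C^\circ$; this degree is the same for both projections. On such a union, $\mu$ has degree at most $2e'\nu$. In particular $\Omega$ has length at most $2e\nu$.

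\emph{Step 3: nodes on a curve of given degree.} Grade $k[t,Y]$ by $\deg t=1$ and $\deg Y=Q$. Let $0\ne A\in k[t,Y]$ have degree $D$, and let $\Omega_A$ be the part of $\Omega$ on which $A$ vanishes. We claim that
\begin{equation}\label{Ecount}
\operatorname{length}\Omega_A\le 4D\nu/N .
\end{equation}
Let $\Gamma_A$ be the union of the components of $\Gamma$ that carry $\Omega_A$, and let $e_A<e$ be its degree over $C^\circ$. It suffices to prove that $e_AN\le2D$.

Scale $A$ so that it lies in $K[\lambda,t,Y]$ and $A_0=A|_{\lambda=0}$ is nonzero. Fix a point $z$ over $t_i$, and put $\tau=t-t_i$. At the $e_A$ points of $\Gamma_A$ over $z$, the function $\mu$ has expansions $\mu_j\in K[[\tau]]$, each of order $N$. These series are distinct, since otherwise three points would have the same values of $t$ and $Y$.

Each $\mu_j$ is a root of $A(\lambda,t,Y_0+\lambda Y_1)$, viewed as an element of $K[[\tau]][\lambda]$ by expanding at $z$. This polynomial is therefore divisible by $\prod_j(\lambda-\mu_j)$. Setting $\lambda=0$ shows that $A_0(t,Y_0)$ has order at least $e_AN$ at $z$.

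Give $\tau$ weight $1$ and $Y-c_i$ weight $N$, and let $m_i$ be the least weight of a term of $A_0$. Suppose that $m_i<e_AN$. The coefficient of $\tau^{m_i}$ in $A_0(t,c_i+\beta\tau^N)$ is then a nonzero polynomial in $\beta$ of degree less than $e$. It is nonzero at one of the $e$ values $\beta_z$, which contradicts the order bound. Hence $m_i\ge e_AN$.

On the other hand, let $a_i$ be the multiplicity of $Y-c_i$ as a factor of $A_0$. Then $m_i\le a_iN+D$ and $\sum_i a_i\le D/Q$. Summing over $i$ gives
\[\rho e_AN\le DN/Q+\rho D=2\rho D,\]
which proves \eqref{Ecount}.

\emph{Step 4: two coprime curves through the nodes.} If $\Omega$ is empty, the conditions of Definition~\ref{Dnodal} hold for a high power of the equation of the projection. So assume that $\Omega$ is nonempty.

Let $\theta(m)$ be the dimension of the space of elements of $k[t,Y]$ of degree at most $m$. Then $\theta(m)-\theta(m-1)>m/Q$. Put $D_0=\nu/\rho$, which is an integer for large $Q$. Since
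\[\theta(D_0)>D_0^2/(2Q)\ge2e\nu,\]
some nonzero $A$ of degree at most $D_0$ vanishes on $\Omega$. We may assume that $A=\prod_jA_j$ is a product of distinct irreducible factors over $k$. Let $D_j=\deg A_j$. By \eqref{Ecount},
\[\theta(D_j+4D_0)-\theta(4D_0)>4D_jD_0/Q\ge\operatorname{length}\Omega_{A_j}.\]
So there is a polynomial $B_j$ of degree at most $D_j+4D_0$ that vanishes on $\Omega_{A_j}$ and is not divisible by $A_j$. Then $B=\sum_jB_jA/A_j$ vanishes on $\Omega$, is coprime to $A$, and has degree at most $5\nu/\rho$.

Let $F(t,Y)$ be the irreducible equation of the plane curve. The map $(t,Y)$ is separable and generically injective, hence birational. So the degree of $F$ in $t$ equals the degree of the function $Y$. This is at least $\nu/2$, because of the pole of $Y$ at $z_0$. Consequently $A$ and $B$ have degree at most $(10/\rho)\deg F\le\epsilon\deg F$. At each node we have $F=\xi\eta$, where $(\xi,\eta)$ is the maximal ideal and so contains $A$ and $B$.

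Finally substitute $t=(x_1/x_0)^{q_1}$ and $Y=(x_2/x_0)^{q_1Q}$, and clear denominators. This multiplies all degrees by $q_1$ and keeps $A$ and $B$ coprime. The resulting data satisfy Definition~\ref{Dnodal} for the image of $C$ under the frame constructed in Step 2.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pbase}(1)]
By Propositions~\ref{Pmodel} and~\ref{Pnodal}, $C$ is defined by two forms over an algebraically closed extension of $K$. The forms, together with Nullstellensatz identities that witness this, are a solution of a finite system of polynomial equations over $K$. That system then has a solution in $K$.
\end{proof}

\subsection{Unions of curves over $\Fp$}

The components of a connected curve can be ordered so that each meets the union of the earlier ones. So Proposition~\ref{Pbase}(2) follows from part (1) and the next lemma.

\begin{lem}\label{Lunion}
Let $K=\Fp$. Let $C'=V(F,G)$ and $C''=V(f,g)$ be curves in $\P^3$ that meet, with $C''$ irreducible and not contained in $C'$. Then $\ara(C'\cup C'')=2$.
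\end{lem}

\begin{proof}
We first arrange that $F$ vanishes on $C''$. Suppose that it does not. The group $\operatorname{Pic}^0(C'')$ is torsion, so there is a form $\tau$ whose zero set on $C''$ is exactly $C'\cap C''$. Taking powers, we may assume $\deg\tau=\deg G$.

At each point of the finite scheme $C''\cap V(F)$, either $\tau$ and $G$ are both nilpotent, or their ratio is a unit. Such a unit has finite order, because $K=\Fp$. Hence $\tau^M=G^M$ on this scheme for some arbitrarily large $M$. It follows that $\tau^M=G^M+\sigma F$ on $C''$ for a form $\sigma$. Replace $G$ by $G^M+\sigma F$. Now $G$ vanishes on $C''$ only where $F$ does, so $F^{M'}=\sigma'G$ on $C''$ for some large $M'$ and some form $\sigma'$. Replace $F$ by $F^{M'}-\sigma'G$. Neither replacement changes $V(F,G)$, and the new $F$ vanishes on $C''$.

Taking powers again, we may assume that $f,g,G$ have one degree, that $\deg F=j\deg G$ with $j\ge2$, and that $F=af+bg$. Put
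\[\Phi=G^{2j-2}f+bF,\qquad \Psi=G^{2j-2}g-aF .\]
These are forms, and $g\Phi-f\Psi=F^2$. Therefore $V(\Phi,\Psi)=V(F,Gf,Gg)=C'\cup C''$.
\end{proof}

\section{Examples and Questions}\label{Se}

We begin with the sharpness of the bound.

\begin{proof}[Proof of Corollary~\ref{Cexact}]
Theorem~\ref{Tmain} gives $\ara X\le n-1$. For curves the reverse inequality is Krull's theorem.

In general, suppose that $\ara X\le n-2$. Then $U=\P^n\setminus X$ is a union of at most $n-2$ affine open sets. Artin vanishing and the Mayer--Vietoris sequence give $H^{2n-2}(U,\Z/\ell)=0$, so $H^2_c(U,\Z/\ell)=0$ by Poincar\'e duality \cite{Mi}. The exact sequence
\[0=H^1(\P^n,\Z/\ell)\to H^1(X,\Z/\ell)\to H^2_c(U,\Z/\ell)\]
then gives $H^1(X,\Z/\ell)=0$.
\end{proof}

\begin{eg}
Every smooth connected projective variety with nontrivial Albanese variety has arithmetic rank exactly $n-1$ in each embedding in $\P^n$. This includes abelian varieties and products $C\times Y$ with $C$ a curve of positive genus. The same holds for Enriques surfaces when $p\ne2$.

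Every irreducible surface in $\P^4$ has arithmetic rank $2$ or $3$. For an irreducible curve in $\P^n$, the $n-1$ equations form a regular sequence. They define a multiple structure of projective dimension $n-1$, the least possible value, in contrast with the structures of \cite{HMMS}.
\end{eg}

The degrees of our equations are very large, but the smallest instance of Lemma~\ref{Lid} is familiar.

\begin{eg}
Take $u=x_1$, $v=S=x_2$, $P=x_0$ and $a=1$. Then $F_1=x_0x_1(x_1+x_2)+x_2^3$ is a nodal cubic, and
\[\Phi=x_3^2+x_0x_3+x_0x_2,\qquad \Psi=x_0x_1^2-2x_1x_2x_3-x_2^2(x_2+x_3).\]
These forms define a double structure on the twisted cubic parametrized by $(1:-s^2(s+1):-s(s+1):s)$. The two points $s=0$ and $s=-1$ lie over the node.
\end{eg}

Theorem~\ref{Tmain} does not cover reducible sets over fields larger than $\Fp$. The only place where $K=\Fp$ was used is Lemma~\ref{Lunion}. Our induction therefore shows that part (2) of the theorem holds over any algebraically closed field of characteristic $p$ over which connected curves in $\P^3$ have arithmetic rank two.

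Our method gives no corresponding bound in characteristic zero, where the shears are linear and (F) fails. We close with that problem and with the next case of the general one.

\begin{qst}
Does Theorem~\ref{Tmain}(1) hold in characteristic zero? In characteristic $p$, is every smooth simply connected projective variety of dimension at least two in $\P^n$ the zero set of $n-2$ forms?
\end{qst}

\end{document}
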